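\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\renewcommand{\H}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\bT}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\G}{\mathbf G}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ua}{\underline{\alpha}}
\newcommand{\uL}{\underline{L}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} (\emph{#2})}

\begin{document}

\title[Scattering for Yang-Mills]{Scattering for the Yang-Mills equation in $4+1$ dimensions. Finite energy.}
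\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the asymptotic behavior near the light cone of every global finite energy solution to the hyperbolic Yang-Mills equation on $\R^{4+1}$. After parallel transport along the cone, the curvature converges in $L^2$ to a free Maxwell field. No smallness, symmetry or decay is assumed. In particular, all solutions below the energy threshold scatter to linear waves modulo gauge. For small energy we also show that every free field is attained, and that generic solutions do not scatter in the Coulomb gauge.
\end{abstract}

\maketitle

\section{Introduction}

Let $\G$ be a compact connected semisimple Lie group, viewed as a group of unitary matrices. Its Lie algebra $\g$ carries an inner product $\la\cdot,\cdot\ra$ which is preserved by $Ad(O)X=OXO^{-1}$. On the Minkowski space $\R^{4+1}$, with metric $m=\mathrm{diag}(-1,1,1,1,1)$, a $\g$ valued one-form $A$ has covariant derivatives and curvature
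\[
D_\mu=\p_\mu+[A_\mu,\cdot],\qquad F_{\mu\nu}=\p_\mu A_\nu-\p_\nu A_\mu+[A_\mu,A_\nu].
\]
We study the long time behavior of solutions to the Yang-Mills equation
\begin{equation}\label{ym}
D^\mu F_{\mu\nu}=0 .
\end{equation}
The equation and its conserved energy
\[
\E(A)=\int_{\R^4}|F|^2\,dx,\qquad |F|^2=\sum_{\mu<\nu}|F_{\mu\nu}|^2,
\]
are unchanged by the scaling $A\to\lambda A(\lambda t,\lambda x)$ and by the gauge transformations
\[
A_\mu\to OA_\mu O^{-1}-\p_\mu O\,O^{-1},\qquad F\to Ad(O)F .
\]

Krieger and Tataru \cite{KT} proved that solutions with small energy are global. Oh and Tataru \cite{OT3} extended this to topologically trivial solutions with energy below $2E_{GS}$, where $E_{GS}$ is the least energy of a nonflat static solution. They also proved that any finite energy solution either scatters or bubbles off a soliton. In these works, scattering stands for the finiteness of a space-time norm. Both point out that one can only hope for some modified form of linear scattering, and neither identifies the asymptotic state. The difficulty is that each wave is rotated by the lower frequency part of $A$. The rotations due to the different dyadic frequencies are square summable, but in general they are not summable.

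We show that this rotation is the only nonlinear effect which survives near the light cone, and that it is given by parallel transport along the cone. For $t\geq1$ and $x=r\omega$, $\omega\in\S^3$, define $\G$ valued maps $w(t,\omega)$ and $W(t,x)$ by
\begin{equation}\label{defW}
\begin{aligned}
&\p_t w=w\,(A_0+\omega^jA_j)(t,t\omega), && w(1,\omega)=I,\\
&\p_rW=W\,\omega^jA_j, && W(t,t\omega)=w(t,\omega).
\end{aligned}
\end{equation}
Thus $W$ transports from $(t,x)$ radially to the cone $r=t$, and then back along a light ray to the time $t=1$. By a \emph{free field} we mean a $\g$ valued two-form $f\in C_tL^2$ which solves the Maxwell equations $df=0$, $\p^\mu f_{\mu\nu}=0$. The notions of finite energy solution and of bubbling are those of \cite{OT3}, and are recalled in Section~\ref{s:local}. Our main result is as follows:

\begin{theorem}\label{t:main}
Let $A$ be a finite energy solution to \eqref{ym} on $[0,\infty)\times\R^4$. Then there is a unique free field $f$ so that
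\begin{equation}\label{main}
\lim_{\gamma\nearrow1}\ \limsup_{t\to\infty}\ \|Ad(W)F(t)-f(t)\|_{L^2(|x|>\gamma t)}=0 .
\end{equation}
Further, exactly one of the following holds:

(i) (Scattering) We have $\E(f)=\E(A)$ and
\begin{equation}\label{scat}
\lim_{t\to\infty}\|Ad(W)F(t)-f(t)\|_{L^2(\R^4)}=0 .
\end{equation}

(ii) (Bubbling) The solution bubbles off a soliton as $t\to\infty$, and $\E(f)\leq\E(A)-E_{GS}$.

In particular, \eqref{scat} holds for every topologically trivial solution with $\E(A)<2E_{GS}$.
\end{theorem}

The region in \eqref{main} contains the whole zone $1\ll t-|x|\ll t$. Hence the theorem also says that no energy can trail behind the light cone while approaching the speed of light. All of the energy is either radiated as a free field, or remains in cones $|x|<\gamma t$ with $\gamma<1$.

In any gauge where $A(t)$ is bounded in $L^4$, such as the Coulomb gauge of \cite{KT}, we may replace $W$ by $w(t,x/|x|)$; see \eqref{W-w}. Then \eqref{scat} is the modified scattering formula
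\[
F(t,x)=Ad\big(w(t,x/|x|)\big)^{-1}f(t,x)+o_{L^2}(1).
\]
Our second result shows that at small energy the field $f$ is arbitrary, and that the factor $w$ cannot be omitted. Coulomb solutions are parametrized by their data $A[0]=(A_x,\p_tA_x)(0)$, which belong to the space $\H$ of divergence free pairs in $\dot H^1\times L^2$.

\begin{theorem}\label{t:small}
There is $\epsilon_0>0$ with the following properties:

(i) (Wave operator) For every free field $f$ with $\E(f)\leq\epsilon_0^2$ there is a global Coulomb solution which satisfies \eqref{scat}.

(ii) (No scattering in the Coulomb gauge) In the ball of radius $\epsilon_0$ in $\H$, the data for which $\|F(t)-f(t)\|_{L^2}\to0$ for some free field $f$ form a meagre set.
\end{theorem}

Theorem~\ref{t:main} settles the radiation part of the soliton resolution problem for global solutions. We do not prove that the remaining energy in case (ii) decomposes into solitons. We also do not claim uniqueness in Theorem~\ref{t:small}(i).

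\subsection{Brief historical remarks}
In $3+1$ dimensions, global existence is due to Eardley-Moncrief \cite{EM} and, in the energy space, to Klainerman-Machedon \cite{KM}. Decay and asymptotics for gauge fields in that dimension have been obtained under weighted assumptions on the data, see for instance \cite{CKL,WYY}. At critical regularity, the rotation of high frequencies by low frequencies was first handled by the parametrix of Rodnianski-Tao \cite{RT}. That construction was developed further in \cite{KS,KST}, and led to the result of \cite{KT}. The large data theory in $4+1$ dimensions is due to Oh-Tataru \cite{OT1,OT2,OT3}.

The closest predecessor of Theorem~\ref{t:main} concerns the scalar energy critical wave equation. There Duyckaerts-Kenig-Merle \cite{DKM} proved that bounded global solutions approach a free wave in each region $|x|>t-U$. The energy in the intermediate zone was then eliminated by Duyckaerts-Jia-Kenig-Merle \cite{DJKM}, in their proof of soliton resolution along a sequence of times. These arguments use profile decompositions and a perturbation theory which is uniform in time in the energy norm. For \eqref{ym}, the known global perturbation theory is in a weaker topology. It does not allow us to discard the low frequency tail of the data, which is exactly the part that makes $w$ diverge.

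\subsection{Ingredients of the proof}
The proof of \eqref{main} takes all of its dispersive information from the small energy theory. It has three parts.

First we show, using the parametrix of \cite{KT}, that on any space-time box a small solution is close to a free field whose plane waves have been rotated by a matrix depending only on their direction. The matrix changes with the size of the box. The relative error is uniform in the box, and tends to zero with the energy.

Next we observe that near the light cone a large solution is locally small, provided one uses the right Lorentz frame. At late times, a sector of aperture $\theta$ is determined by data which have energy $O(\theta)$ after a boost by the factor $\theta^{-1}$. We extend these data by reflection and apply the first part. As $\theta$ is at our disposal, the approximation becomes exact in the limit. The causal sets used here are unions of null half-spaces, as in \cite{DKM}.

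Finally, we integrate the equation for the radiative component of $F$ along outgoing rays, testing it against parallel sections. Such gauges go back to Cronstr\"om \cite{C} and \cite{EM}. In $4+1$ dimensions the energy flux alone makes the error integrable. This identifies the rotation with $W$, and turns bounds on time averages into bounds at all times.

\subsection{Notation and Conventions}
Implicit constants depend only on $\G$, unless indicated by subscripts. We write $\E(t;S)$ for the energy at time $t$ in a set $S$, and $P_k$ for the spatial Littlewood-Paley projections.

We set $u=t-r$, $L=\p_t+\p_r$ and $\uL=\p_t-\p_r$. For vectors $b,c\in\R^4$ orthogonal to $\omega$, the null components of $F$ are
\[
\ua_b=F(\uL,b),\quad \alpha_b=F(L,b),\quad \rho=F(\p_t,\p_r),\quad \sigma_{bc}=F(b,c).
\]
They are viewed as forms on $\S^3$. The last three are collected in $F_g=(\alpha,\rho,\sigma)$, and
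\[
|F|^2=\tfrac12|\ua|^2+\tfrac12|\alpha|^2+|\rho|^2+|\sigma|^2 .
\]
The covariant derivative on $\S^3$ at fixed $t,r$ is denoted by $D_\omega$. In the direction $b$ it equals $\nabla_b+r[A(b),\cdot]$.

Let $\cL$ be the space of $\g$ valued one-forms on $\S^3$, depending on $u\in\R$, which are square integrable for $du\,d\omega$. Norms of functions of $(u,\omega)$ refer to this measure. We define elements of $\cL$ by
\[
\psi(t)=r^{3/2}\ua(t),\qquad R(t)=Ad(W(t))\psi(t),
\]
extended by zero to $u\geq t$. Conversely, for $\varphi\in\cL$ we denote by $\iota\varphi$ the two-form on $\R^{4+1}$ with $\ua=r^{-3/2}\varphi(t-r,\omega)$, whose other null components vanish.

\subsection{Structure of the paper}
Section~\ref{s:local} recalls the local theory and the energy inequalities. Section~\ref{s:transport} contains the transport estimate and some linear bounds. In Section~\ref{s:proof} we state Proposition~\ref{p:local}, which linearizes a large solution in thin sectors, and we derive Theorem~\ref{t:main} from it. The proposition is proved in the next two sections. Section~\ref{s:small} deals with small solutions, and Section~\ref{s:boost} reduces the general case to them. Theorem~\ref{t:small} is proved in Section~\ref{s:coulomb}.

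\section{Local theory and energy bounds}\label{s:local}

A \emph{finite energy solution} is a connection with $(A,\p_tA)\in C_t(H^1_{loc}\times L^2_{loc})$ and $F\in C_tL^2$, which is a limit of regular solutions in this topology. Its initial data are $(a_j,e_j)=(A_j,F_{0j})(0)$, and they satisfy the Gauss equation $D^je_j=0$. We use the following facts from \cite{OT2}, see in particular Theorems 1.22 and 1.23 there.

\begin{proposition}[\cite{OT2}]\label{p:lwp}
a) Every finite energy solution can be placed in the temporal gauge $A_0=0$. In this gauge, the data in a ball determine the solution in the domain of dependence of that ball. The data can be approximated by smooth data, and the corresponding smooth solutions converge to $A$ in $C_tH^1\cap C^1_tL^2$ on compact sets.

b) Data in $H^1\times L^2$ on a ball, with energy below a universal constant, generate a temporal solution in the whole past and future domain of dependence of the ball. This solution is smooth if the data are smooth, and it depends continuously on the data in $C_tH^1_{loc}\cap C_t^1L^2_{loc}$.
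\end{proposition}

For a finite energy solution, the equations \eqref{defW} are solved for almost every $\omega$. If solutions converge in $C_tH^1_{loc}$, then at each time $w$ and $W$ converge locally in measure, and the same holds for the other parallel transports used below. Hence it suffices to prove the estimates of this section and of Lemma~\ref{l:transport} for regular solutions.

We say that $A$ \emph{bubbles off a soliton} as $t\to\infty$ if there are $t_n\to\infty$, $x_n$ and $r_n$, with $\limsup|x_n|/t_n<1$ and $r_n/t_n\to0$, so that $r_nA(t_n+r_nt,x_n+r_nx)$ converges modulo gauge, in $H^1_{loc}([-\frac12,\frac12]\times\R^4)$, to a Lorentz transform of a nonflat static solution of finite energy. The next statement follows from the Bubbling, Threshold and Dichotomy Theorems of \cite{OT3}. It is not used in the proof of \eqref{main}.

\begin{proposition}[\cite{OT3}]\label{p:bubble}
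If $A$ is global forward in time and $\limsup_{t\to\infty}\E(t;|x|<\gamma t)>0$ for some $\gamma<1$, then $A$ bubbles off a soliton. Topologically trivial solutions with energy below $2E_{GS}$ are global and do not bubble.
\end{proposition}

The stress tensor
\[
\bT_{\mu\nu}=2\la F_{\mu}{}^{\lambda},F_{\nu\lambda}\ra-\tfrac12m_{\mu\nu}\la F_{\kappa\lambda},F^{\kappa\lambda}\ra
\]
is divergence free, and is nonnegative on pairs of future causal vectors. Also $\bT(\p_t,\p_t)=|F|^2$ and $\bT(\p_t,L)=|F_g|^2$. Thus for a solution of energy $E$ on $t\geq0$, the function $\E(t;u<U)$ is nonincreasing in $t$ for each $U\in\R$, and the flux through each outgoing cone is at most $E$. Integrating over $u$ in an interval $J$ we get
\begin{equation}\label{flux}
\iint_{t\geq0,\ u\in J}|F_g|^2\,dxdt\leq|J|E .
\end{equation}
Similarly, let $X$ be a constant future unit vector and let $S\subset\{t\geq t_*\}$ be a compact subset of a hyperplane orthogonal to $X$. Integrating over the causal past $J^-(S)$ we obtain
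\begin{equation}\label{en-X}
\int_S\bT(X,X)\leq\int_{J^-(S)\cap\{t=t_*\}}\bT(X,\p_t)\,dx .
\end{equation}
The same holds for $S\subset\{t\leq t_*\}$, with the causal future in place of the causal past.

\section{Transport along outgoing rays}\label{s:transport}

\subsection{The transport estimate}
In polar coordinates, the angular components of \eqref{ym} and the Bianchi identity read
\[
D_L(r\ua_b)+D_{\uL}(r\alpha_b)+\ua_b-\alpha_b=2D^c\sigma_{cb},\qquad
D_L(r\ua_b)-D_{\uL}(r\alpha_b)=2D_b\rho ,
\]
where $D_b$, $D^c$ are components of $D_\omega$. Adding them we get
\begin{equation}\label{transport}
D_L\psi_b=r^{1/2}\big(\tfrac12\alpha_b+D^c\sigma_{cb}+D_b\rho\big).
\end{equation}
Only $F_g$ appears on the right, and this gives the following bounds.

\begin{lemma}\label{l:transport}
Let $A$ be a finite energy solution on $t\geq0$ with energy at most $E$. Let $2\leq2U\leq t\leq t'$, and let $\varphi\in\cL$ be bounded and supported in $|u|\leq U$. Then with $\tilde\varphi=Ad(W(t))^{-1}\varphi$ we have
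\begin{equation}\label{frozen}
|\la R(t')-R(t),\varphi\ra|\lesssim_{E,U}t^{-1/2}\big(\|\varphi\|_{L^\infty}+\|D_\omega\tilde\varphi\|_{L^2}\big).
\end{equation}
Further, with $n(t)=\|tA_x(t,t\omega)\|_{L^2(\S^3)}$ we have
\begin{equation}\label{dw}
\|\nabla_\omega w(t)\|_{L^2(\S^3)}\lesssim n(1)+n(t)+(E\log t)^{1/2},
\end{equation}
and if $\varphi$ is smooth then
\begin{equation}\label{frozen-smooth}
|\la R(t')-R(t),\varphi\ra|\lesssim_{E,U,\varphi}t^{-1/4}(1+n(1)).
\end{equation}
\end{lemma}

\begin{proof}
Extend $\tilde\varphi$ to times $\tau\geq t$ by $D_L\tilde\varphi=0$, and set $N(\tau)=\|r^{3/2}F_g(\tau)\|_{L^2(|u|\leq U)}$. By \eqref{flux} we have $\int N^2d\tau\leq2UE$. Since $D_LD_b\tilde\varphi=r[\alpha_b,\tilde\varphi]$ and $r\approx\tau$, the Cauchy-Schwarz inequality gives
\[
\|D_\omega\tilde\varphi(\tau)\|_{L^2}\lesssim\|D_\omega\tilde\varphi(t)\|_{L^2}+\|\varphi\|_{L^\infty}\big(UE\log(\tau/t)\big)^{1/2}.
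\]
We pair \eqref{transport} with $\tilde\varphi$ and integrate by parts on $\S^3$ to obtain
\[
\Big|\frac{d}{d\tau}\la\psi,\tilde\varphi\ra\Big|\lesssim\tau^{-1}N(\tau)\big(\|\tilde\varphi\|_{L^2}+\|D_\omega\tilde\varphi\|_{L^2}\big).
\]
As $\int_t^\infty\tau^{-2}(1+\log(\tau/t))d\tau=2t^{-1}$, the variation of $\la\psi,\tilde\varphi\ra$ over $[t,t']$ is bounded by the right hand side of \eqref{frozen}.

At time $t$ this pairing equals $\la R(t),\varphi\ra$. At time $t'$, the sections $\tilde\varphi(t')$ and $Ad(W(t'))^{-1}\varphi$ differ by the holonomy around the parallelogram $\{t\leq\tau\leq t'\}$, with retarded time between $0$ and $u$, at fixed $\omega$. The distance of this holonomy to the identity is bounded by the integral of $|\rho|$ over the parallelogram. Hence
\[
\|\tilde\varphi(t')-Ad(W(t'))^{-1}\varphi\|_{L^2}\lesssim_U\|\varphi\|_{L^\infty}\int_t^{t'}\tau^{-3/2}N(\tau)\,d\tau\lesssim_{E,U}t^{-1}\|\varphi\|_{L^\infty}.
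\]
Since $\|\psi(t')\|_{\cL}^2\leq2E$, the bound \eqref{frozen} follows.

Now let $A^W_\omega$ be the connection form on $\S^3$ after the gauge transformation $W$. In this gauge the radial component of the connection vanishes, and so does its $L$ component on the cone $u=0$. Thus $\p_rA^W_\omega$ has size at most $r|F|$, and on the cone $LA^W_\omega$ has size $r|\alpha|$. By the flux bound on the cone and the energy bound at time $t$,
\[
\|A^W_\omega(t)|_{u=0}\|_{L^2(\S^3)}\lesssim n(1)+(E\log t)^{1/2},\qquad
\|A^W_\omega(t)\|_{L^2(|u|\leq U)}\lesssim_{E,U}n(1)+(\log t)^{1/2}.
\]
The first bound gives \eqref{dw}. The second, combined with \eqref{frozen}, gives \eqref{frozen-smooth}.
\end{proof}

We also note that \eqref{defW} directly implies, for $t\geq2U$, that
\begin{equation}\label{W-w}
\|W(t)-w(t)\|_{L^4(|u|\leq U)}\lesssim_Ut^{-3/4}\|A(t)\|_{L^4(\R^4)} .
\end{equation}

\subsection{Free fields}
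We recall some standard consequences of the theory of radiation fields, see \cite{F}, \cite[Theorem 2.1]{DKM} and \cite[Theorem 1.1]{CL}. A free field can be written as $f=db$, where $b_0=0$, $\Box b=0$ and $b[t]\in\H$. It has a radiation field $R=\lim_{t\to\infty}\psi(t)\in\cL$, and $f(t)-\iota R\to0$ in $L^2(\R^4)$. The map $f\mapsto R$ is a bijection onto $\cL$, with $\E(f)=\frac12\|R\|_\cL^2$. Its inverse is the plane wave expansion
\begin{equation}\label{plane}
f(t,x)=\int_{\S^3}g(t-x\cdot\zeta,\zeta)\,d\zeta .
\end{equation}
Here the components of $g(\cdot,\zeta)$ are obtained from those of $R(\cdot,\zeta)$ by Fourier multipliers in $u$ which are homogeneous of degree $3/2$.

For a bounded map $M:\S^3\to\mathrm{End}(\g)$, we denote by $Mf$ the free field with radiation field $MR$. Equivalently, $M(\zeta)$ is applied to the plane waves in \eqref{plane} with direction $\zeta$. A Lorentz transformation therefore takes $Mf$ to a field of the same form, with $M$ composed with the induced diffeomorphism of $\S^3$.

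The bound \eqref{frozen} also applies to free fields, with $W=I$ and $D_\omega=\nabla_\omega$. Letting $t'\to\infty$ and expanding the square, for $\varphi$ supported in $|u|\leq U\leq t/2$ we get
\begin{equation}\label{free-asy}
\|f(t)-\iota\varphi\|_{L^2}^2\leq\tfrac12\|R-\varphi\|_\cL^2+C_{\E(f),U}\,t^{-1/2}\big(\|\varphi\|_{L^\infty}+\|\nabla_\omega\varphi\|_{L^2}\big).
\end{equation}
Next, $\E(t;u>U)$ is nondecreasing in $t$ and has the limit $\frac12\|R\|^2_{L^2(u>U)}$. Hence
\begin{equation}\label{free-supp}
R=0\ \text{ in }u>U\quad\Longrightarrow\quad f=0\ \text{ in }u>U .
\end{equation}

Our last linear bound shows that a free field which stays in a thin layer around the cone must be seen in the corresponding part of the radiation field.

\begin{lemma}\label{l:layer}
Let $0<\theta<1/10$, $T>0$, $\lambda>0$ and $\omega_*\in\S^3$. Assume that the radiation field of $f$ vanishes for $|u|<\theta^2T$, $\angle(\omega,\omega_*)<\theta/2$. Then
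\[
T^{-1}\|f\|^2_{L^2(\Lambda)}\lesssim_\theta\lambda\,\E(f),\qquad
\Lambda=\{20T\leq t\leq40T,\ |u|\leq\lambda T,\ \angle(\omega,\omega_*)\leq\theta/4\}.
\]
\end{lemma}

\begin{proof}
We may assume that $T=1$ and $\lambda\leq\theta^2/4$. Let $\mu=\theta/20$, and let $c$ be a small universal constant. It suffices to consider the part $\Lambda'$ of $\Lambda$ where $\omega$ is within the angle $c\mu^2$ of a given direction $\omega_0$. We split $f=f'+f''$, where $f'$ contains the directions in \eqref{plane} with $\angle(\zeta,\omega_0)\leq\mu$.

For these directions and $(t,x)\in\Lambda'$ we have $\angle(\zeta,\omega_*)<\theta/2$ and
\[
|t-x\cdot\zeta|\leq\lambda+82\mu^2\leq\theta^2/2 .
\]
Away from the origin, the kernels of the multipliers defining $g$ are $O(|u|^{-5/2})$. Hence $|g(t-x\cdot\zeta,\zeta)|\lesssim_\theta\|R(\cdot,\zeta)\|_{L^2}$, and $|f'|^2\lesssim_\theta\E(f)$ in $\Lambda'$. This suffices, as $|\Lambda'|\lesssim\lambda$.

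The components of $f''$ are scalar waves $v$ which contain only directions with $\angle(\zeta,\omega_0)>\mu$. Let $B<\infty$ be the best constant so that $\|v\|_{L^2(\Lambda')}\leq B\|v\|$ for all such waves, where $\|v\|$ is the conserved $L^2$ norm of $(v,|D|^{-1}\p_tv)$. We can write $v=(\p_t+\omega_0\cdot\nabla)\phi$, where $\nabla_{t,x}\phi$ is a wave of the same type and $\|\nabla_{t,x}\phi\|\lesssim\mu^{-2}\|v\|$. In $\Lambda'$ we have $|v|\leq|L\phi|+c\mu^2|\nabla\phi|$. The flux bound for the scalar wave equation gives $\|L\phi\|_{L^2(\Lambda')}\lesssim\lambda^{1/2}\mu^{-2}\|v\|$. Therefore
\[
B\leq C\lambda^{1/2}\mu^{-2}+CcB .
\]
We absorb the last term and conclude.
\end{proof}

\section{The proof of the main result}\label{s:proof}

Let $A$ be as in Theorem~\ref{t:main}, with energy $E>0$. For small $\theta$ we choose a maximal $\theta/10$ separated set $\{\omega_j\}\subset\S^3$. Let $C_j$ and $C_j'$ be the caps with center $\omega_j$ and radius $\theta/2$, respectively $\theta/4$. Both families cover $\S^3$ with bounded overlap. Given $T$, we consider the sectors
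\[
\cW_j=\{t>20T,\ |u|<\theta^2T,\ \omega\in C_j\},\qquad
\cW_j(\tau)=\cW_j\cap\{\tau\leq t\leq2\tau\}.
\]
The main step in the proof is the following:

\begin{proposition}\label{p:local}
Assume that $\theta$ is small enough, depending on $E$, and that $T$ is large enough, depending on $\theta$ and $A$. Then for each $j$ there are a gauge transformation $O_j\in H^1_{loc}(\cW_j)$, a free field $f_j$, Lipschitz maps $M_{j,\tau}:\S^3\to SO(\g)$ for $\tau\geq20T$, and a number $\epsilon_j$, so that
\begin{equation}\label{loc-size}
\sum_j\epsilon_j^2\lesssim\theta E,\qquad \E(f_j)\lesssim\theta^{-1}\epsilon_j^2,
\end{equation}
and, for all $\tau\geq20T$,
\begin{equation}\label{loc-approx}
\tau^{-1}\|Ad(O_j)F-M_{j,\tau}f_j\|^2_{L^2(\cW_j(\tau))}\lesssim\theta^{-1}\epsilon_j^3 .
\end{equation}
In addition, denoting by $A^{j}$ the transform of $A$ by $O_j$, we have
\begin{equation}\label{loc-reg}
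\|\nabla M_{j,\tau}\|_{L^\infty}\lesssim_{\theta,T}\tau^{1/4},\qquad
\tau^{-1}\|A^{j}\|^4_{L^4(\cW_j(\tau))}\lesssim_{\theta,T}1 .
\end{equation}
\end{proposition}

The point is that, by \eqref{loc-size}, the sum of the errors in \eqref{loc-approx} is $O(\eta)$, where
\[
\eta=\theta^{1/2}E^{3/2}
\]
tends to zero with $\theta$. The proposition is proved in Section~\ref{s:boost}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Denote by $R_j$ the radiation field of $f_j$.

\step{1}{The rotated free fields}
We apply \eqref{free-asy} to $M_{j,\tau}f_j$ and $M_{j,\tau}\varphi$, where $\varphi\in C_c^\infty$ approximates $R_j$. By \eqref{loc-reg}, the last term there is $O(\tau^{-1/4})$. Hence, for fixed $\theta$ and $T$,
\begin{equation}\label{rot-asy}
\lim_{\tau\to\infty}\ \sup_{\tau\leq t\leq2\tau}\|(M_{j,\tau}f_j)(t)-\iota M_{j,\tau}R_j\|_{L^2(\R^4)}=0 .
\end{equation}

\step{2}{Convergence in the wave zone}
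We claim that there is $R\in\cL$ so that, for each $U\geq1$,
\begin{equation}\label{zone}
\lim_{t\to\infty}\|Ad(W)F(t)-\iota R\|_{L^2(|u|<U)}=0 .
\end{equation}
Fix $U$ and $\theta$, and then $T$ with $\theta^2T>U$. Let $\chi_j(\omega)$ be a smooth partition of unity subordinate to the caps $C_j$. Choose $\varphi_j\in C_c^\infty(\{|u|<U\})$ with $\sum_j\|R_j-\varphi_j\|^2_{L^2(|u|<U)}\leq\eta$. For $t\in[\tau,2\tau]$ we set
\[
\tilde\varphi(t)=\sum_j\chi_j\,Ad(O_j(t))^{-1}M_{j,\tau}\varphi_j .
\]
This is bounded uniformly in $t$ and $\tau$. By \eqref{loc-approx} and \eqref{rot-asy}, for large $\tau$ we have
\[
\tau^{-1}\int_\tau^{2\tau}\|F(t)-\iota\tilde\varphi(t)\|^2_{L^2(|u|<U)}\,dt\lesssim\eta .
\]
We compute $D_\omega$ of the $j$-th term of $\tilde\varphi$ in the gauge $A^j$. By H\"older's inequality,
\[
\|rA^j(t)\|_{L^2(\{|u|<U\}\times C_j)}\lesssim_Ut^{1/4}\|A^j(t)\|_{L^4(dx)},
\]
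where the last norm is over the time slice of $\cW_j$. Thus, by \eqref{loc-reg} and Chebyshev's inequality, there are arbitrarily large times $t_0$ so that
\[
\|F(t_0)-\iota\tilde\varphi(t_0)\|^2_{L^2(|u|<U)}\lesssim\eta,\qquad
\|D_\omega\tilde\varphi(t_0)\|_{L^2}\leq Ct_0^{1/4},
\]
with $C$ independent of $t_0$. Let $\varphi=Ad(W(t_0))\tilde\varphi(t_0)$. For $t\geq t_0$ we have
\[
\|Ad(W)F(t)-\iota\varphi\|^2_{L^2(|u|<U)}=\E(t;|u|<U)-\la R(t),\varphi\ra+\tfrac12\|\varphi\|_\cL^2 .
\]
The first term on the right has a limit as $t\to\infty$, since it is a difference of bounded monotone functions. By \eqref{frozen}, the second varies by $O(t_0^{-1/4})$ on $[t_0,\infty)$. So if $t_0$ is large enough, then the left hand side is $O(\eta)$ for all $t\geq t_0$.

As $\eta$ is arbitrary, $R(t)$ is Cauchy in $L^2(|u|<U)$, and $F_g(t)\to0$ in the same region. The limit $R$ satisfies $\frac12\|R\|^2_\cL\leq E$, and \eqref{zone} follows.

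\step{3}{The intermediate zone}
We claim that for $U\geq1$, small $\theta$ and $0<\lambda<\theta^2$ we have
\begin{equation}\label{inter}
\limsup_{t\to\infty}\E(t;U<u<\lambda t/40)\lesssim\eta+\|R\|^2_{L^2(u>U)}+C_\theta\lambda E .
\end{equation}
Let $T$ be large. We first let $\tau\to\infty$ in \eqref{loc-approx}. Comparing pointwise norms, which are not affected by $O_j$, $M_{j,\tau}$ or $W$, from \eqref{rot-asy} and \eqref{zone} we obtain
\begin{equation}\label{RjR}
\big\||R_j|-|R|\big\|^2_{L^2(\{|u|<\theta^2T\}\times C_j)}\lesssim\theta^{-1}\epsilon_j^3 .
\end{equation}
Next we use \eqref{loc-approx} with $\tau=20T$. We split
\[
M_{j,20T}f_j=f^1+f^2+f^3
\]
by restricting its radiation field to $\{u\leq U\}$, to $\{U<u<\theta^2T\}\times C_j$, and to the remaining set. Consider the region
\[
\Lambda_j=\{20T<t<40T,\ U<u<\lambda T,\ \omega\in C_j'\}\subset\cW_j(20T).
\]
By \eqref{free-supp}, $f^1$ vanishes there. By \eqref{RjR},
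\[
\E(f^2)\lesssim\theta^{-1}\epsilon_j^3+\|R\|^2_{L^2(\{u>U\}\times C_j)} .
\]
Lemma~\ref{l:layer} applies to $f^3$, and gives $T^{-1}\|f^3\|_{L^2(\Lambda_j)}^2\leq C_\theta\lambda\,\E(f_j)$. We sum over $j$, using \eqref{loc-size}, to get
\[
T^{-1}\int_{20T}^{40T}\E(t;U<u<\lambda T)\,dt\lesssim\eta+\|R\|^2_{L^2(u>U)}+C_\theta\lambda E .
\]
Now $\E(t;u<\lambda T)$ is nonincreasing in $t$, while $\E(t;u<U)$ converges as $t\to\infty$. Hence the same bound holds for $\E(40T;U<u<\lambda T)$, up to an error which tends to zero as $T\to\infty$. This proves \eqref{inter}.

\step{4}{Conclusion}
Let $f$ be the free field with radiation field $R$. For the region $u<-U$ we have $\E(t;u<-U)\leq\E(0;|x|>U)$. For $f$ we have $\lim_{t\to\infty}\|f(t)\|_{L^2(|u|>U)}^2=\frac12\|R\|^2_{L^2(|u|>U)}$. We combine these with \eqref{zone} and \eqref{inter}, choosing first $U$ large, then $\theta$ small, and then $\lambda$ small. This yields \eqref{main}. Conversely, \eqref{main} determines the radiation field of $f$, so $f$ is unique.

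If $\E(t;|x|<\gamma t)\to0$ for each $\gamma<1$ then (i) follows, since $f$ has the same property. Otherwise $A$ bubbles off a soliton, by Proposition~\ref{p:bubble}. Then for all $\gamma$ close to $1$, the cone $|x|<\gamma t$ contains energy at least $E_{GS}-o(1)$ along a sequence of times. By \eqref{main} this gives $\E(f)\leq\E(A)-E_{GS}$. The two cases are exclusive, and the last assertion of the theorem follows from Proposition~\ref{p:bubble}.
\end{proof}

\section{Small energy solutions on space-time boxes}\label{s:small}

\subsection{A review of the small energy theory}
Here we list what we need from \cite{KT}, using the numbering of its first arXiv version. Data with $\|A[0]\|_\H\leq\epsilon\ll1$ generate a global solution in the Coulomb gauge $\p^jA_j=0$, which satisfies
\begin{equation}\label{kt-env}
\|P_kA[t]\|_\H\lesssim c_k,\qquad
\|\nabla_xA_0(t)\|_{L^2}\lesssim\|A_x(t)\|_{L^4}\|\p_tA_x(t)\|_{L^2}.
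\end{equation}
The frequency envelope $c_k$ is the convolution of $\|P_kA[0]\|_\H$ with a fixed summable sequence, so $\|c\|_{\ell^2}\lesssim\epsilon$. The flow is continuous in $\H$, locally in time. For some $s\in(\frac12,1)$ it is also globally Lipschitz in $\dot\H^s=\dot H^s\times\dot H^{s-1}$, with $A_0$ measured in $\dot H^s$. For these facts see Theorems 1 and 2, the comments following Theorem 1, and Sections 2 and 4 of \cite{KT}.

The parametrix of \cite[Section 6]{KT} at frequency $2^k$ is built from $\g$ valued symbols $\Psi^k_h(t,x,\zeta)$ and $\G$ valued symbols $O^k_h(t,x,\zeta)$, related by
\[
\p_hO^k_h=\Psi^k_hO^k_h,\qquad h\leq k-\kappa .
\]
Here $\zeta=\xi/|\xi|$, and $\kappa$ is a large universal constant. Let $\cO^k_h(t)$ be the left quantization of $Ad(O^k_h)$, after this symbol is averaged on the scale $2^{-k}$ so that its spatial frequencies are much smaller than $2^k$. These operators act on functions of frequency $2^k$, and we set $\cO^k=\cO^k_{k-\kappa}$. The parametrices for the two half waves may be taken to be complex conjugate, so we keep only one of them and take real parts.

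\begin{proposition}[\cite{KT}]\label{p:kt}
The following hold, with a small universal constant $\delta>0$:

a) At fixed time, $\|\cO_h^k\|_{L^2\to L^2}\lesssim1$ and $\|[\nabla_{t,x},\cO^k]\|_{L^2\to L^2}\lesssim\epsilon2^k$.

b) With $\phi_k=\cO^k(0)^*P_k(A_x+i|D|^{-1}\p_tA_x)(0)$ we have
\[
\big\|\nabla_{t,x}\big(P_kA_x-\mathrm{Re}\,\cO^ke^{-it|D|}\phi_k\big)\big\|_{L^\infty L^2}\lesssim\epsilon^{1/2}c_k .
\]

c) $\|\p_h\cO^k_h\|_{L^\infty L^2\to L^6L^2}\lesssim\epsilon2^{-h/6}$.

d) For $N\geq0$ and $k'\geq k$ we have the pointwise bounds
\[
|\nabla_x^N\nabla_{t,x}Ad(O^k_h)|\lesssim_N\epsilon2^{(N+1)h},\qquad|\Psi^k_h|\lesssim\epsilon,
\]
\[
|\nabla_\zeta\Psi^k_h|\lesssim\epsilon2^{\delta(k-h)},\qquad
|\Psi^k_h-\Psi^{k'}_h|\lesssim\epsilon2^{\delta(h-k)/2}.
\]
\end{proposition}

Part (a) is \cite[Proposition 8.3]{KT}. For (b), Propositions 4.1 and 6.3 there show that $P_kA_x$ and the parametrix solve the same paradifferential Cauchy problem up to small errors, and Proposition 6.1 bounds their difference. We have weakened the small factor to $\epsilon^{1/2}$. Part (c) is the decomposable $L^6L^\infty$ bound for $\Psi^k_h$ in Lemma 7.5, used together with Lemma 7.1. The first bound in (d) is from Section 7.4. For the others, $\Psi^k_h$ is a sum of pieces with dyadic angle $\vartheta\gtrsim2^{\delta(h-k)}$, and it depends on $k$ only through this lower cutoff. By Lemma 7.5 with $q=r=\infty$, each piece has size $\epsilon\vartheta^{1/2}$, and its $\zeta$ derivative has size $\epsilon\vartheta^{-1/2}$.

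\subsection{Freezing the renormalization}
On a box of size $T$, the frequencies of $A$ above $T^{-1}$ have little effect on $\cO^k$ at most times, while the lower frequencies produce a symbol which is almost constant. This leads to a description of the solution in which only Fourier multipliers appear.

\begin{proposition}\label{p:box}
Let $A$ be a Coulomb solution with $\|A[0]\|_\H\leq\epsilon\ll1$. Then there are a free field $f$ with $\E(f)\lesssim\epsilon^2$, and maps $M_T:\S^3\to SO(\g)$ with $\|\nabla M_T\|_{L^\infty}\lesssim T^{1/4}$, so that
\begin{equation}\label{box}
T^{-1}\|F-M_Tf\|^2_{L^2(|t|\leq T,\ |x|\leq T)}\lesssim\epsilon^3,\qquad T\geq1 .
\end{equation}
\end{proposition}

\begin{proof}
Let $h_T=-\log_2T$ and $N^k_h(\zeta)=Ad(O^k_h(0,0,\zeta))$. We regard functions of $\zeta$ as Fourier multipliers. Fix a Schwartz function $\chi$ with Fourier support in the unit ball and $|\chi|\geq1$ on the unit ball, and set $\chi_h(x)=\chi(2^hx)$.

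\step{1}{Reduction to a multiplier}
For $h=\min(h_T,k-\kappa)$ and $v$ at frequency $2^k$ we claim that
\begin{equation}\label{freeze}
\|\chi_h(\cO^k-N^k_h)v\|_{L^2([-T,T]\times\R^4)}\lesssim\epsilon T^{1/2}\|v\|_{L^\infty L^2}.
\end{equation}
The difference $\cO^k-\cO^k_h$ vanishes unless $h=h_T$. In that case, by (c) and H\"older's inequality in time, it contributes
\[
T^{1/3}\int_{h_T}^\infty\epsilon2^{-h'/6}dh'\lesssim\epsilon T^{1/2}.
\]
For $|t|\leq T\leq2^{-h}$, the first bound in (d) shows that the symbol of $\chi_h(\cO^k_h-N^k_h)$ is a Schwartz function of $2^hx$ with seminorms $O(\epsilon)$, uniformly in $\zeta$. By Fourier inversion in $x$, this operator is a superposition of Fourier multipliers followed by modulations, with total mass $O(\epsilon)$. This proves \eqref{freeze}.

\step{2}{Removing the dependence on $k$}
For $h\leq0$ we define $M(h,\zeta)\in SO(\g)$ by
\[
\p_hM=[\Psi^\kappa_h(0,0,\zeta),M\,\cdot\,],\qquad M(0)=I,
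\]
and we set $M_T=M(h_T)$. By (d) we have
\[
|\nabla_\zeta M_T|\lesssim\int_{h_T}^0\epsilon2^{-\delta h}dh\lesssim T^{1/4},\qquad |M(h)-M_T|\lesssim\epsilon|h-h_T| .
\]
Let $h_k=\min(0,k-\kappa)$. For $h\leq h_k$, the orthogonal matrices $N^k_h(N^k_{h_k})^{-1}$ and $M(h)M(h_k)^{-1}$ solve linear equations in $h$ and agree at $h=h_k$. Their coefficients are skew-symmetric, and by (d) they differ by $O(\epsilon2^{\delta(h-h_k)/2})$. So the two matrices differ by $O(\epsilon)$. With
\[
\tilde\phi_k=M(h_k)^{-1}N^k_{h_k}\phi_k ,
\]
which does not depend on $T$, for $h$ as in Step 1 we obtain
\begin{equation}\label{Nk-M}
\|N^k_h\phi_k-M_T\tilde\phi_k\|_{\dot H^1}\lesssim\epsilon(1+h_T-h)c_k .
\end{equation}

\step{3}{Summation}
Since $A[0]$ is divergence free, (a) gives $\|\mathrm{div}\,\tilde\phi_k\|_{L^2}=\|\mathrm{div}\,\phi_k\|_{L^2}\lesssim\epsilon c_k$. Hence we may replace $\tilde\phi_k$ in \eqref{Nk-M} by its divergence free part. Having done so, we define
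\[
b=\mathrm{Re}\,e^{-it|D|}\sum_k\tilde\phi_k,\qquad f=db,\qquad
e_k=\nabla_{t,x}\big(P_kA_x-\mathrm{Re}\,e^{-it|D|}M_T\tilde\phi_k\big).
\]
From (a), (b), \eqref{freeze} and \eqref{Nk-M} we get
\[
\|\chi_he_k\|_{L^2([-T,T]\times\R^4)}\lesssim\epsilon^{1/2}(1+h_T-h)T^{1/2}c_k,\qquad h=\min(h_T,k-\kappa).
\]
For $k\geq h_T+\kappa$ we have $h=h_T$, and the functions $\chi_{h_T}e_k$ are localized at frequency $2^k$. They are therefore almost orthogonal. For $k<h_T+\kappa$ the function $\chi_he_k$ has frequency $O(2^k)$, so Bernstein's inequality gains the factor $(2^kT)^2$ when we restrict to $|x|\leq T$. This makes the sum over these $k$ converge. Altogether,
\[
\Big\|\sum_ke_k\Big\|_{L^2(|t|\leq T,\ |x|\leq T)}\lesssim\epsilon^{3/2}T^{1/2}.
\]
The remaining terms in $F$ are $\nabla_xA_0$ and $[A_\mu,A_\nu]$. By \eqref{kt-env} and the Sobolev embedding, they are $O(\epsilon^2)$ in $L^\infty L^2$. This gives \eqref{box}.
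\end{proof}

\section{Lorentz boosts and the reduction to small energy}\label{s:boost}

\subsection{Extension by reflection}
We need to extend data from one side of a Lipschitz graph while preserving the Gauss equation. In such a domain this can be done by reflection. We write $y=(y_1,y')\in\R\times\R^3$.

\begin{lemma}\label{l:extend}
Let $\Omega=\{y_1>h(y')\}$, where $|\nabla h|\leq2$. Let $(a,e)\in H^1_{loc}\times L^2_{loc}$ satisfy the Gauss equation in a neighborhood of $\overline\Omega$, and have energy $\epsilon^2\ll1$ in $\Omega$. Then there are Coulomb data on $\R^4$, with norm $O(\epsilon)$ in $\H$, which in $\Omega$ are equivalent to $(a,e)$ by an $H^2_{loc}$ gauge transformation.
\end{lemma}

\begin{proof}
The map $\Phi(y)=(2h(y')-y_1,y')$ is a bi-Lipschitz involution which preserves volume and fixes $\p\Omega$. We extend $a$ outside $\Omega$ as the one-form $\Phi^*a$, and $e$ as the vector field $-\Phi_*e$. The extension $\bar a$ is the pullback of $a$ by the Lipschitz map which folds $\R^4$ onto $\overline\Omega$. Hence $\bar a\in L^4_{loc}$ and $d\bar a\in L^2_{loc}$, and the curvature of $\bar a$ is the pullback of the curvature of $a$. The new energy is $O(\epsilon^2)$. For a $\g$ valued test function $\phi$ we have
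\[
\int_{\R^4}\la\bar e^j,D_j\phi\ra\,dy=\int_\Omega\la e^j,D_j(\phi-\phi\circ\Phi)\ra\,dy=0,
\]
because $\phi-\phi\circ\Phi$ vanishes on $\p\Omega$. So the Gauss equation holds on $\R^4$.

The mollifications of $\bar a$ converge in $L^4_{loc}$, and their curvatures converge in $L^2_{loc}$. By Uhlenbeck's theorem \cite{U}, on each ball they have Coulomb representatives which are $O(\epsilon)$ in $\dot H^1\cap L^4$. The gauge transformations are locally bounded in $W^{1,4}$. Passing to weak limits, first in the mollification and then in the radius, we obtain $O\in W^{1,4}_{loc}$ which takes $(\bar a,\bar e)$ to $(\tilde a,\tilde e)$, with $\p^j\tilde a_j=0$ and $\|\tilde a\|_{\dot H^1\cap L^4}\lesssim\epsilon$. In $\Omega$ we have $dO=Oa-\tilde aO$, so $O\in H^2_{loc}(\Omega)$.

Finally, we solve $\p^j(\tilde e_j+\p_jA_0+[\tilde a_j,A_0])=0$ for $A_0\in\dot H^1$ by a contraction. The desired data are $(\tilde a,\tilde e+\nabla A_0+[\tilde a,A_0])$.
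\end{proof}

\subsection{The proof of Proposition~\ref{p:local}}
The statement is gauge covariant, so we place $A$ in the temporal gauge. Choose $r_0$ so that the initial energy in $|x|>r_0$ is small. Applying Proposition~\ref{p:lwp} in all balls contained in this region, we extend $A$ to the open set
\[
\mathcal D=\{t>0\}\cup\{|x|>r_0+|t|\}.
\]
On compact subsets of $\mathcal D$ it is a limit of smooth solutions. We now fix $j$, and rotate so that $\omega_j=e_1$.

\step{1}{The boosted frame}
We define coordinates $(s,y)$ by
\[
s+y_1=\frac{t+x_1}{T},\qquad s-y_1=\frac{t-x_1}{\theta^2T},\qquad y'=\frac{x'}{\theta T}.
\]
This is a boost followed by a dilation, and $t^2-|x|^2=\theta^2T^2(s^2-|y|^2)$. The unit normal to the new time slices is
\[
X=\frac1{2\theta}(\p_t+\p_1)+\frac\theta2(\p_t-\p_1).
\]
For $z\in\R^3$ with $|z|\leq\frac12$ we consider the unit vectors
\[
\zeta_z=\frac{(1-|z|^2,2z)}{1+|z|^2},\qquad\omega_z=\frac{(1-\theta^2|z|^2,2\theta z)}{1+\theta^2|z|^2}.
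\]
The directions $\omega_z$ fill a cap which contains $C_j$ and has radius at most $\theta$. A direct computation gives
\begin{equation}\label{planes}
t-x\cdot\omega_z=c_z\theta^2T(s-y\cdot\zeta_z),\qquad c_z=\frac{1+|z|^2}{1+\theta^2|z|^2}\in[1,\tfrac54].
\end{equation}
We work in the set
\[
\cP=\bigcup_{|z|\leq1/2}\{s-y\cdot\zeta_z<1\},
\]
which contains the causal past of each of its points. Since $\zeta_z\cdot e_1\geq\frac35$, each slice $\cP\cap\{s=s_0\}$ has the form $\{y_1>h(y')\}$ with $|\nabla h|\leq\frac43$.

Consider a point of $\overline\cP$ with $s\geq10$. If $|y|\leq s+1$, then for some $z$ the component of $y$ along $\zeta_z$ is at least $s-1$, and the orthogonal component has length at most $2\sqrt s$. Hence $y_1\geq\frac35(s-1)-\frac85\sqrt s>0$. This gives $s+y_1\geq10$ and $s-y_1\geq-1$, and therefore
\begin{equation}\label{near}
t\geq4T\qquad\text{if }|y|\leq s+1 .
\end{equation}
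If $|y|>s+1$, then $|x|^2-t^2\geq\theta^2T^2(|y|+s)$, while $|x|+|t|\lesssim T(|y|+s)$. So with a universal $c>0$ we have
\begin{equation}\label{far}
|x|-|t|\geq c\theta^2T\qquad\text{if }|y|>s+1 .
\end{equation}
In particular $\overline\cP\cap\{s\geq10\}\subset\mathcal D$ for large $T$.

Next consider a point of $\cW_j(\tau)$. Taking $\omega_z=x/|x|$ in \eqref{planes} shows that it belongs to $\cP$. We also have $s+y_1\geq38$, $s-y_1\geq-1$ and $|s|+|y|\lesssim\tau/T$. Thus
\begin{equation}\label{W-in-box}
\cW_j(\tau)\subset\cP\cap\{11<s\leq C\tau/T,\ |y|\leq C\tau/T\}.
\end{equation}

\step{2}{The energy in the boosted frame}
We exhaust $\mathcal D$ by compact sets, and on each of them we choose smooth solutions which converge rapidly to $A$ in the space-time $H^1$ norm. By Fubini's theorem there is $s_0\in[10,11]$ so that, for each of these sequences, the data induced on $\{s=s_0\}$ converge in $H^1\times L^2$. Let $(a,e)$ be the data induced by $A$, let $\Omega=\cP\cap\{s=s_0\}$, and let $\epsilon_j^2$ be the energy of $(a,e)$ in $\Omega$. By scale invariance, $\epsilon_j^2=\int_\Omega\bT(X,X)$.

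By \eqref{flux} there is a time $t_*\in[T,2T]$, independent of $j$, with
\begin{equation}\label{tstar}
\int_{|u|\leq2\theta^2T}|F_g(t_*)|^2\,dx\leq4\theta^2E .
\end{equation}
For the part of $\Omega$ in \eqref{far} we apply \eqref{en-X}, in both time directions, with the slice $t=0$. As $\bT(X,\p_t)\lesssim\theta^{-1}|F|^2$, this part contributes $O(\theta^{-1})\E(0;|x|>c\theta^2T)$.

For the part in \eqref{near} we apply \eqref{en-X} with the slice $t=t_*$. Its past is contained in $\cP$. The region $u<-2\theta^2T$ again contributes $O(\theta^{-1})\E(0;|x|>c\theta^2T)$. By \eqref{planes}, the remaining points of $\cP\cap\{t=t_*\}$ satisfy $|u|\leq2\theta^2T$ and $\angle(x,e_1)\lesssim\theta$. Now $\bT(\p_t+\p_1,\p_t)$ is the analogue of $|F_g|^2$ with $\omega$ replaced by $e_1$. At these points it is therefore $O(|F_g|^2+\theta^2|F|^2)$, and
\[
\bT(X,\p_t)\lesssim\theta^{-1}|F_g|^2+\theta|F|^2 .
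\]
We have proved that
\[
\epsilon_j^2\lesssim\int_{|u|\leq2\theta^2T,\ \angle(x,\omega_j)\lesssim\theta}\big(\theta^{-1}|F_g|^2+\theta|F|^2\big)(t_*)\,dx+\theta^{-1}\E(0;|x|>c\theta^2T).
\]
There are $O(\theta^{-3})$ values of $j$, and the domains of integration have bounded overlap. By \eqref{tstar}, for large $T$ we obtain $\sum_j\epsilon_j^2\lesssim\theta E$. In particular each $\epsilon_j$ is small.

\step{3}{Comparison with a small solution}
By Lemma~\ref{l:extend}, there is a global Coulomb solution $\tilde A$ in the coordinates $(s,y)$, of size $O(\epsilon_j)$ in $\H$, whose data at time $s_0$ are gauge equivalent to $(a,e)$ in $\Omega$. We claim that $A$ and $\tilde A$ are gauge equivalent in $\cP\cap\{s>s_0\}$, by a transformation $O_j\in H^1_{loc}$.

Indeed, this set is a union of backward cones $J$ whose bases are closed balls in $\Omega$. On such a cone, we place the smooth approximations of $A$ in the gauge $A_s=0$, by parallel transport from $\{s=s_0\}$. These gauge transformations converge in measure and are bounded in $H^1(J)$. Their limit is the parallel transport for $A$, which does not depend on $J$. The data of the transformed solutions converge to $(a,e)$. So by Proposition~\ref{p:lwp}(b), applied in the coordinates $(s,y)$, the transformed solutions converge to the temporal solution with data $(a,e)$. By Proposition~\ref{p:lwp}(a), this temporal solution is also obtained from $\tilde A$, by a change of gauge in $\Omega$ followed by parallel transport. The claim follows.

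\step{4}{Return to the original frame}
We apply Proposition~\ref{p:box} to $\tilde A$, obtaining $\tilde f$ and $\tilde M$. Let $f_j$ be $\tilde f$, written in the coordinates $(t,x)$. The boost changes its energy by a factor of at most $\theta^{-1}$, which completes the proof of \eqref{loc-size}. Let $M_{j,\tau}$ be $\tilde M_{C\tau/T}$, composed with the map of directions induced by the boost. Then $M_{j,\tau}f_j$ is $\tilde M_{C\tau/T}\tilde f$, written in the coordinates $(t,x)$. The bounds \eqref{loc-reg} follow from the bound for $\nabla\tilde M$, from $\|\tilde A\|_{L^\infty L^4}\lesssim1$, and from \eqref{W-in-box}.

Finally, let $H$ be any two-form, and let $\tilde H$ be the same form in the coordinates $(s,y)$. The boost changes the components of a two-form by a factor $O(\theta^{-1})$, and the dilation is by $\theta T$. Hence
\[
\iint|H|^2\,dxdt\lesssim\theta^{-2}\cdot\theta T\iint|\tilde H|^2\,dyds .
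\]
By \eqref{W-in-box} and \eqref{box} we conclude that
\[
\|Ad(O_j)F-M_{j,\tau}f_j\|^2_{L^2(\cW_j(\tau))}\lesssim\theta^{-1}T\cdot\frac\tau T\,\epsilon_j^3 ,
\]
which is \eqref{loc-approx}. \qed

\section{The Coulomb gauge}\label{s:coulomb}

In this section we prove Theorem~\ref{t:small}. All solutions here are small Coulomb solutions, so case (i) of Theorem~\ref{t:main} applies to them. By the trace inequality we have $n(t)\lesssim\|A_x(t)\|_{\dot H^1}\lesssim1$ in Lemma~\ref{l:transport}. Also, since $s>\frac12$, convergence of data in $\dot\H^s$ implies local $L^2$ convergence of the traces of $A$ on the light cone. It therefore implies convergence in $L^2(\S^3)$ of the parallel transports along bounded pieces of the cone.

\subsection{The wave operator}
The data at a large time $T$ must already contain the rotation which the solution will have acquired by that time. We find this rotation as a fixed point.

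\begin{proof}[Proof of Theorem~\ref{t:small}(i)]
Let $R$ be the radiation field of $f$, and choose $R_n\in C_c^\infty$ with $R_n\to R$ in $\cL$.

\step{1}{The fixed point}
Fix $n$, and let $T$ be large. Let $\mathcal K$ be the set of maps $M:\S^3\to\mathrm{End}(\g)$ which have operator norm at most $1$ almost everywhere, and satisfy $\|\nabla M\|_{L^2}\leq T^{1/4}$. This is a convex compact subset of $L^2$. For $M\in\mathcal K$, let $db^M$ be the free field with radiation field $MR_n$, and let $A^M$ be the Coulomb solution with $A^M[T]=b^M[T]$.

The map $M\mapsto b^M[T]$ is continuous from $L^2$ into $\dot\H^s$. Hence $M\mapsto Ad(w^M(T))^{-1}$ is continuous in $L^2$, and by \eqref{dw} it takes $\mathcal K$ into $\mathcal K$. By Schauder's theorem there is $M\in\mathcal K$ with
\begin{equation}\label{fixed}
M=Ad(w^M(T))^{-1}.
\end{equation}

Now let $T\to\infty$. By \eqref{free-asy} we have $db^M(T)-\iota MR_n\to0$ in $L^2$, while $\iota MR_n\to0$ in $L^\infty$ at time $T$. As $b^M$ is divergence free, $P_kb^M(T)\to0$ in $L^\infty$ for each $k$. We also have
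\begin{equation}\label{bM-env}
\|P_kb^M[T]\|_\H\lesssim\|P_k(D_u)R_n\|_\cL ,
\end{equation}
with a slightly wider projection on the right. It follows that $\|b^M(T)\|_{L^4}\to0$. Then \eqref{kt-env} shows that $F^M(T)-db^M(T)\to0$ in $L^2$. Together with \eqref{fixed} and \eqref{W-w}, this gives $R^M(T)\to R_n$ in $\cL$. We can therefore choose $T_n\to\infty$ and solutions $A^n$ with
\begin{equation}\label{RnTn}
\|R^n(T_n)-R\|_\cL\to0 .
\end{equation}

\step{2}{The limit}
By \eqref{bM-env} and \eqref{kt-env}, the data $A^n[1]$ have frequency envelopes which converge in $\ell^2$. So on a subsequence they converge weakly in $\H$, and strongly in $H^1_{loc}\times L^2_{loc}$. Let $A$ be the Coulomb solution with the limiting data at time $1$.

The electric fields $e^n=\p_tA^n_x-\nabla A^n_0-[A_x^n,A^n_0]$ also converge in $L^2_{loc}$ at time $1$. Indeed, the Gauss equation reads
\[
\Delta A^n_0=[A^{n,j},e^n_j]-\p^j[A^n_j,A^n_0].
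\]
Here $A^n_x$ converges in $L^4_{loc}$, and $(A_0^n,e^n)$ is bounded in $\dot H^1\times L^2$. So the right hand side is precompact in $H^{-1}_{loc}$, and $A_0^n$ is precompact in $H^1_{loc}$. The limit solves the same uniquely solvable equation as $A_0$.

The quantity $Ad(W)F$ depends on the gauge only through its values on the sphere $t=r=1$. We may thus compute it in the temporal gauge, starting from time $1$. By Proposition~\ref{p:lwp}(b), for each fixed $t$ we have $R^n(t)\to R^A(t)$ weakly in $\cL$. For $\varphi\in C^\infty_c$ and large $t\leq T_n$, the bound \eqref{frozen-smooth} gives
\[
|\la R^n(T_n)-R^n(t),\varphi\ra|\lesssim_\varphi t^{-1/4}.
\]
We let $n\to\infty$, using \eqref{RnTn}, and then $t\to\infty$. This shows that the free field associated to $A$ by Theorem~\ref{t:main} has radiation field $R$. Hence \eqref{scat} holds.
\end{proof}

\subsection{The failure of linear scattering}
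We first exhibit free waves with small energy whose integral along the outgoing rays is large. Let $g$ be a real Schwartz function whose Fourier support is compact and avoids the origin. For $1\leq i\leq4$ set
\[
b(t,x)=\int_{\S^3}g(t-x\cdot\zeta)(e_i-\zeta_i\zeta)\,d\zeta .
\]
This is a divergence free wave with Schwartz data, and its energy is comparable to $\|g\|^2_{\dot H^{-1/2}}$. By Fubini's theorem,
\begin{equation}\label{phase}
\int_0^\infty\omega\cdot b(t,t\omega)\,dt=\int_0^\infty g\,du\int_{\S^3}\frac{\omega_i-(\omega\cdot\zeta)\zeta_i}{1-\omega\cdot\zeta}\,d\zeta=|\S^3|\,\omega_i\int_0^\infty g\,du .
\end{equation}
For the last equality, the vector with these components is parallel to $\omega$ by symmetry, and its inner product with $\omega$ is $\int(1+\omega\cdot\zeta)d\zeta$. The dilations $g\to\lambda g(\lambda\,\cdot)$ preserve both $\int_0^\infty g\,du$ and the $\dot H^{-1/2}$ norm. Averaging many widely separated dilates, for any $\tau\in\R$ we find waves $b$ of arbitrarily small energy for which \eqref{phase} equals $\tau\omega_i$.

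\begin{proof}[Proof of Theorem~\ref{t:small}(ii)]
Let $\eta>0$ be a small constant, depending only on $\G$. Denote by $\mathcal S_m$ the set of data in the ball for which
\[
\|\psi(t)-\psi(t')\|_\cL\leq\eta\,\E(A)^{1/2}\qquad\text{for all }t,t'\geq m .
\]
These sets are closed, by the local in time continuity of the flow. If $F(t)-f(t)\to0$ then $\psi(t)$ converges in $\cL$, so the data belong to some $\mathcal S_m$. It suffices to show that each $\mathcal S_m$ has empty interior.

Otherwise $\mathcal S_m$ has an interior point $A^*[0]\neq0$, which by density we may take in $\dot\H^s$. Let $\epsilon^2=\E(A^*)$, and let $R^*$ be the radiation field given by Theorem~\ref{t:main}, so that $\|R^*\|^2_\cL=2\epsilon^2$. Choose $\varphi\in C_c^\infty$ with $\|R^*-\varphi\|_\cL\leq\eta\epsilon$. For any solution we have
\[
\|R(t)-\varphi\|^2_\cL\leq2\E(A)-2\la R(t),\varphi\ra+\|\varphi\|^2_\cL .
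\]
We choose $m'\geq m$ large, and then a small neighborhood $\mathcal U\subset\mathcal S_m$ of $A^*[0]$. By \eqref{frozen-smooth} and the continuity of the flow up to time $m'$, the right hand side is $O(\eta^2\epsilon^2)$ for all data in $\mathcal U$ and all $t\geq m'$. Using also \eqref{W-w} and the definition of $\mathcal S_m$, for the same data and times we get
\[
\|Ad(w(t))\psi(t)-\varphi\|_\cL\lesssim\eta\epsilon,\qquad\|\psi(t)-\psi^*\|_\cL\lesssim\eta\epsilon,
\]
where $\psi^*$ is the value of $\psi(m')$ for the solution $A^*$. It follows that $\|\psi^*\|_\cL\geq\epsilon$, and that
\begin{equation}\label{no-rot}
\|Ad(w(t)^{-1}w(t'))\psi^*-\psi^*\|_\cL\lesssim\eta\epsilon\qquad\text{for data in }\mathcal U\text{ and }t,t'\geq m' .
\end{equation}

Now let $Y\in\g$, and let $b$ be a wave as above for which \eqref{phase} equals $\tau\omega_i$. Set $b_\lambda(t,x)=\lambda^{-1}b(t/\lambda,x/\lambda)$. If the energy of $b$ is small enough, then the data $A^*[0]+b_\lambda[0]Y$ belong to $\mathcal U$ for all $\lambda>0$. Denote the corresponding solution by $A^\lambda$.

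The data of $\lambda A^\lambda(\lambda t,\lambda x)$ differ from $b[0]Y$ by $O(\lambda^{s-1})$ in $\dot\H^s$. On the other hand $bY$ is an exact Coulomb solution, with $A_0=0$. Hence for fixed $K$, as $\lambda\to\infty$,
\[
w^\lambda(\lambda/K)^{-1}w^\lambda(\lambda K)\to\exp\Big(Y\int_{1/K}^K\omega\cdot b(t,t\omega)\,dt\Big)\qquad\text{in }L^2(\S^3).
\]
We insert this in \eqref{no-rot} and let $K\to\infty$, to obtain
\[
\|Ad(e^{\tau\omega_iY})\psi^*-\psi^*\|_\cL\lesssim\eta\epsilon .
\]
The implicit constant is independent of $\tau$, $i$ and $Y$. Let $Y$ run over an orthonormal basis of $\g$. Since $\g$ has trivial center, there is a small $\tau>0$, depending only on $\G$, so that
\[
\sum_{i,Y}|Ad(e^{\tau\omega_iY})v-v|^2\gtrsim\tau^2|v|^2,\qquad v\in\g,\quad\omega\in\S^3 .
\]
This gives $\tau\epsilon\lesssim\tau\|\psi^*\|_\cL\lesssim\eta\epsilon$, which is a contradiction if $\eta$ is small enough.
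\end{proof}

\end{document}
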